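\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{nota}[thm]{}
\newtheorem{ass}[thm]{Assumption}
\numberwithin{equation}{section}

\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ev}{ev}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
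\newcommand{\HH}{\mathbb H}
\newcommand{\GG}{\mathbb G}
\newcommand{\OO}{\mathcal O}
\newcommand{\M}{\mathcal M}
\newcommand{\mg}{\mathcal M_g}
\newcommand{\G}{\mathcal G}
\newcommand{\B}{\mathcal B}
\newcommand{\C}{\mathcal C}
\newcommand{\I}{\mathcal I}
\newcommand{\K}{\mathcal K}
\newcommand{\T}{\mathcal T}
\newcommand{\Y}{\mathcal Y}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\cP}{\mathcal P}
\newcommand{\cH}{\mathcal H}
\newcommand{\Jb}{\overline{\mathcal J}}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\sC}{\mathsf C}
\newcommand{\pD}{{}^pD^{\geq 0}}

\begin{document}

\title{The Picard group of the universal variety of linear series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the rational Picard group of the variety of linear series of degree $d$ and dimension $r$ on curves of genus $g\geq 4$, away from a locus of codimension at least two in moduli. For all but finitely many triples $(g,r,d)$ with Brill--Noether number $\rho\geq 0$, it is generated by three tautological classes. For $\rho\geq 3$ we also find generators of the integral Picard group. It follows that the rational divisor class group of the principal component of the Hilbert scheme of smooth curves is tautological modulo the divisors that are contracted in moduli. We show that such divisors exist, and that they can span a subgroup of arbitrarily large rank.
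\end{abstract}

\maketitle

\section{Introduction}

A family $p:\C\to H$ of smooth curves in $\PP^r$ has three obvious divisor classes on its base, namely
\begin{equation}\label{E:ABC}
\sA=p_*(\xi^2),\qquad \sB=p_*(\xi\cdot\omega),\qquad \sC=p_*(\omega^2),
\end{equation}
where $\xi$ is the hyperplane class and $\omega$ is the relative canonical class. One expects that the natural complete families carry no other rational divisor classes. This is the content of the ``standard conjectures'' discussed by Harris and Morrison in \cite[Chap.~2]{HM}. For $r=1$ it is the Picard rank conjecture for Hurwitz spaces, recently proved by Wen \cite{Wen} after the work of \cite{DP}, \cite{Mul}, \cite{LL}. For $r=2$ it is a conjecture of Diaz and Harris on Severi varieties \cite{DH}. For $r\geq 3$ the basic case is the \emph{principal component} of the Hilbert scheme, the one that dominates the moduli stack $\mg$. Kouvidakis \cite{Kou} computed its Picard group in degree $d\geq 2g+1$, where it is an open subset of a projective bundle over the universal Jacobian.

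Here we treat every $r$ throughout the Brill--Noether range. The new cases are those of special curves, for which there is no such bundle structure. They include the spaces that are generically finite over $\mg$, whose tautological classes are the source of many effective divisors on $\overline{\M}_g$ (see \cite{Kho}).

\vspace{0.2cm}

The statements need some notation. Put
$$s:=g-d+r,\qquad \rho:=g-(r+1)s .$$
Let $\pi:\G=\G^r_d\to\mg$ be the stack of triples $(C,L,V)$, where $L\in\Pic^d(C)$ and $V\subseteq H^0(L)$ has dimension $r+1$. The universal line bundle $\mathcal L$ and the universal subspace $\mathcal V$ exist only on a $\GG_m$-gerbe over $\G$, but the class $\xi:=c_1(\mathcal L)-c_1(\mathcal V)/(r+1)$ descends. Hence \eqref{E:ABC} defines classes $\sA,\sB,\sC$ on $\G$. Writing $d_p$ for the determinant of cohomology, the four line bundles
\begin{equation}\label{E:taut}
d_p(\omega),\qquad d_p(\mathcal L),\qquad d_p(\omega\otimes\mathcal L),\qquad \det\mathcal V
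\end{equation}
have $\GG_m$-weights $0$, $d-g+1$, $d+g-1$ and $r+1$. The products of their powers that have weight zero descend to $\G$. We call them the \emph{tautological line bundles}.

The stack $\G$ may be reducible and very singular over special curves. Our main result concerns its restriction $\G_U$ to an open subset $U\subseteq \mg$ that is \emph{big}, meaning that its complement has codimension at least two.

\begin{mainthm}\label{T:A}
Assume that $g\geq 4$ and $\rho\geq 0$. If $\rho\leq 2$, assume moreover that $g\geq 25000$. Then there is a big open subset $U\subseteq\mg$ such that $\G_U$ is a smooth irreducible variety and the following hold.
\begin{enumerate}[(i)]
\item $\Pic(\G_U)\otimes\Q$ is generated by $\sA,\sB,\sC$. These classes are a basis if $r\geq1$ and $s\geq 2$.
\item If $\rho\geq 3$, then every line bundle on $\G_U$ is tautological.
\end{enumerate}
\end{mainthm}

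For $g\geq4$ and $\rho\geq 0$, the hypotheses exclude only finitely many triples $(g,r,d)$. We do not know whether the conclusion fails for any of them, and we have not optimized the constant.

For $r\geq 3$ and $\rho\geq0$, let $\cH_{d,g,r}$ be the normalization of the principal component of the Hilbert scheme of smooth nondegenerate curves of degree $d$ and genus $g$ in $\PP^r$. Call a prime divisor of $\cH_{d,g,r}$ \emph{contracted} if its image in $\mg$ has codimension at least two.

\begin{mainthm}\label{T:B}
Let $r\geq 3$. Under the hypotheses of Theorem \ref{T:A}, the group $\Cl(\cH_{d,g,r})\otimes\Q$ is generated by $\sA,\sB,\sC$ and the classes of the contracted divisors.
\end{mainthm}

The contracted divisors cannot be omitted.

\begin{mainthm}\label{T:C}
Let $k\geq 10$ and $(g,r,d)=(2k-2,\,k-2,\,3k-6)$, so that $\rho=0$. Then $\cH_{d,g,r}$ has $\lfloor k/2\rfloor-4$ contracted divisors that are linearly independent in $\Cl(\cH_{d,g,r})\otimes\Q$. In particular, $\sA,\sB,\sC$ do not generate this group if $k\geq 16$.
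\end{mainthm}

So, for Weil divisors on the principal component, the standard conjecture is false as it stands, and it becomes true once a locus of codimension two is removed from $\mg$ (with finitely many triples left open). We do not decide whether a nonzero combination of contracted divisors can be Cartier.

\vspace{0.2cm}

The proof of Theorem \ref{T:A} has four steps. The first shows that $\G$ is smooth outside a locus of codimension two in $\mg$, and of codimension four if $\rho\leq 2$. A subvariety of $\mg$ of small codimension has a nonzero cohomology class. By Harer stability, its closure then contains a curve obtained from one of small genus by creating many cusps close to each other. A residue computation shows that linear series on such a curve are unobstructed. When $\rho\geq 3$, this step and the Lefschetz theorem of Fulton--Lazarsfeld suffice.

When $\rho\leq 2$, the fibers of $\pi$ are too small for a Lefschetz theorem. The second step shows that a class $\alpha\in H^2(\G_U)$ nevertheless extends to all of $\G$, including the components of excess dimension. We can therefore restrict $\alpha$ to very special curves, whose varieties of linear series are large and explicit. The third step does this for double covers of curves of genus $7$, and finds that $\alpha$ agrees there with a tautological class $\tau$. These covers detect $H^4(\mg)$. So the push-forward of $(\alpha-\tau)^2$ vanishes on all of $\mg$, and similarly on the locus of cuspidal curves. The last step deduces $\alpha=\tau$ from the Hodge index theorem, applied over a general surface in the Satake compactification.

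Section \ref{S:prel} gathers the known results that we use. Section \ref{S:obs} carries out the first step, and Section \ref{S:large} settles the case $\rho\geq3$. Sections \ref{S:ext}, \ref{S:double} and \ref{S:small} contain the other three steps. Theorems \ref{T:B} and \ref{T:C} are proved in Section \ref{S:Hilb}.

\subsection{Relation to earlier work}
For $r=1$ the stack $\G$ is smooth, and Theorem \ref{T:A}(i) amounts to a case of Wen's theorem \cite{Wen}, which we do not use. Wen treats pencils with $\rho\geq 3$ by applying \cite{FL} on every fiber of $\pi$, and Section \ref{S:large} follows the same route; see also \cite{Deb}. His argument for small $\rho$ in large genus, like that of \cite{LL}, relies on the description of branched covers by monodromy, which is not available for $r\geq 2$. The use of cuspidal curves in Brill--Noether theory is due to Eisenbud and Harris \cite{EH83}, and the bookkeeping with orders of vanishing in Section \ref{S:obs} is that of the Sato Grassmannian \cite{SW}. Section \ref{S:ext} is a relative version of the construction in \cite[\S1]{FL}. The integral statement in Theorem \ref{T:A} rests on the Picard group of the universal Jacobian stack, computed by Melo and Viviani \cite{MV}.

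\subsection*{Notations}
\begin{nota}
The ground field is $\CC$. Cohomology has rational coefficients unless we say otherwise, and $W_\bullet$ is the weight filtration. We write $\HH$ for the local system with fibers $H^1(C)$ attached to a family of smooth curves. A subscript denotes base change. Pull-backs of classes are often denoted by the same letter.
\end{nota}

\section{Preliminaries}\label{S:prel}

\begin{nota}\emph{Linear series on integral curves.}\label{N:G}

Let $\I$ be the stack of integral curves of arithmetic genus $g$ with only nodes and ordinary cusps. It is a smooth Deligne--Mumford stack, open in the stack of pseudostable curves (see \cite{HH}). Let $\I_1\subset\I$ be the open substack of curves with at most one singular point, and let $\K\cong\M_{g-1,1}$ be the locus in $\I_1$ of curves with a cusp.

The relative compactified Jacobian $\Jb\to\I$ parametrizes torsion-free sheaves $F$ of rank one with $\chi(F)=d+1-g$. It is flat and projective of relative dimension $g$, and $\Jb$ is smooth (\cite{AIK}, \cite{AK}, \cite{FGvS}). The Hilbert scheme $\Hilb^j(X)$ of a curve $X\in\I$ is an integral local complete intersection of dimension $j$ \cite{AIK}. The relative Hilbert schemes of a family that is versal for its singularities are smooth \cite{She}.

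We extend $\pi:\G\to\mg$ over $\I$ by allowing torsion-free sheaves in place of $L$. The line bundles \eqref{E:taut} extend as well. Tensoring the universal sheaf with $\OO\to\omega^m\otimes p^*(p_*\omega^m)^\vee$ and with its cokernel, for $m\gg0$, represents its cohomology by a map $E_0\to E_1$ of vector bundles of weight one. Thus $\G$ is the zero locus of a section of $\Hom(\mathcal V,E_1)$ on the twisted Grassmann bundle
$$\GG:=\Gr(r+1,E_0)\longrightarrow\Jb .$$
For every smooth $T\to\I$, the localized Euler class of this section is an algebraic cycle $[\G_T]^{\rm vir}$ of dimension $\dim T+\rho$, and every component of $\G_T$ has at least this dimension. We get maps
$$\pi_!:H^i(\G_T)\to H^{i-2\rho}(T),\qquad \beta\mapsto\pi_*(\beta\cap[\G_T]^{\rm vir}),$$
which are $H^*(T)$-linear and commute with pull-back between smooth bases \cite[Chaps.~14 and 19]{Ful}.

\begin{fact}[Melo--Viviani {\cite[Thm.~A(i), Thm.~5.2]{MV}}]\label{F:MV}
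For $g\geq3$, the Picard group of the stack of pairs $(C,L)$, with $C\in\mg$ and $\deg L=d$, is freely generated by $d_p(\omega)$, $d_p(\mathcal L)$ and $d_p(\omega\otimes\mathcal L)$. Their classes have the same rational span as $p_*(c_1(\mathcal L)^2)$, $p_*(c_1(\mathcal L)\,\omega)$ and $p_*(\omega^2)$.
\end{fact}

In particular, over $\mg$ the tautological line bundles have the same rational span as $\sA,\sB,\sC$. A \emph{tautological class} is a linear combination of their first Chern classes.
\end{nota}

\begin{nota}\emph{The moduli space of curves.}

Let $\Gamma_{h}^{n}$ be the mapping class group of a surface of genus $h$ with one boundary circle and $n$ marked points.

\begin{fact}\label{F:Mg}
\noindent
\begin{enumerate}[(i)]
\item \textup{(\cite{AC98})} For $g\geq 3$ we have $H^1(\M_{g,n})=0$, and $\lambda,\psi_1,\dots,\psi_n$ is a basis of $H^2(\M_{g,n})$. Hence $H^1(\mg,\HH)=0$, and $\lambda\neq0$ in $H^2(\Gamma_3^0)$.
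\item \textup{(\cite{Har}, \cite{Bol}, \cite{Loo}, \cite{MW})} In degrees $i\leq(2h-2)/3$, the ring $H^*(\M_{h,n})$ is the polynomial ring on the $\kappa_j$ and the $\psi_j$. In the same degrees, gluing a fixed surface along the boundary gives a surjection $H_i(\Gamma_h^n)\to H_i(\M_{g,n})$ for $g\geq h$.
\item \textup{(see \cite{ACG}, \cite{HM})} The Hodge class contracts $\overline M_g$ onto the normal Satake compactification $M_g^{\rm Sat}$. The image of $\Delta_1$ has codimension $2$, and the general fiber over it is obtained by moving the attaching point on the component of genus $g-1$. The other boundary divisors have images of codimension $3$.
\end{enumerate}
\end{fact}

By (iii), a general curve section of $M_g^{\rm Sat}$ is a complete curve contained in any given big open subset $U$. In particular $\OO(U)=\CC$.
\end{nota}

\begin{nota}\emph{Topological tools.}

\begin{fact}\label{F:top}
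Let $T$ be a smooth Deligne--Mumford stack of pure dimension $n$.
\begin{enumerate}[(i)]
\item If $T'\subseteq T$ is open, then $W_iH^i(T)\to W_iH^i(T')$ is surjective.
\item If $T$ is a variety with a smooth projective compactification that has no holomorphic $1$-forms, for instance if $H^1(T)=0$, then $c_1:\Pic(T)\to H^2(T,\Z)$ is injective with torsion-free cokernel.
\item Let $D$ be a constructible complex with $D[n]\in\pD$. If $Z\subset T$ is closed of codimension at least $c$, then $H^i(T,D)\to H^i(T\setminus Z,D)$ is injective for $i<c$ and bijective for $i<c-1$.
\item Let $D$ be as in (iii), let $T$ be locally closed in a projective space, and let $S$ be a general linear section of dimension two. Then $H^i(T,D)\to H^i(S,D)$ is bijective for $i<2$ and injective for $i=2$.
\end{enumerate}
\end{fact}
\begin{proof}
For (i) see \cite{Del}. In (ii), $\Pic(T)$ is finitely generated, and both claims follow from the Kummer sequences. For (iii), the functor $i_Z^!$ preserves $\pD$, so the local cohomology of $D$ along $Z$ starts in degree $n-\dim Z$. For (iv), the direct image of $D[n]$ on the projective space lies in $\pD$ and commutes with restriction to a general hyperplane. One then applies Artin vanishing to the complement of that hyperplane, and iterates. See \cite[\S4]{BBD}.
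\end{proof}

\begin{fact}[Fulton--Lazarsfeld {\cite[\S\S1--2]{FL}}]\label{F:FL}
Let $C$ be any smooth curve and let $d\leq g-1$. Embed $G^r_d(C)$ in the Grassmann bundle $G^r_{d+m}(C)$ by adding $m\gg0$ distinct base points. Then $H^i(G^r_{d+m}(C),G^r_d(C);\Z)=0$ for $i\leq\rho$.
\end{fact}
\end{nota}

\section{Obstructed curves}\label{S:obs}

In this section we bound from below the codimension of the locus over which $\G$ is singular.

Let $F$ be a torsion-free sheaf of rank one on $X\in\I$. An \emph{obstruction} for $F$ is a nonzero tensor $Q=\sum_j u_j\otimes t_j\in H^0(F)\otimes\Hom(F,\omega_X)$ such that
\begin{equation}\label{E:obs}
\sum_j u_jt_j=0,\qquad \sum_j u_j't_j=0
\end{equation}
in local trivializations on the smooth locus. In other words, $Q$ is killed by the Petri map and by the Gaussian map.

\begin{defi}
The curve $X$ is \emph{obstructed} if some $F$ with $\chi(F)=d+1-g$ and $h^0(F)\geq r+1$ has an obstruction. We write $\ZZ\subset\I$ for the set of obstructed curves. We let $U\subset\mg$ be the set of smooth unobstructed curves without nontrivial automorphisms.
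\end{defi}

\begin{thm}\label{T:obs}
\noindent
\begin{enumerate}[(i)]
\item If $g\geq4$, then $U$ is a big open subset of $\mg$.
\item If $0\leq\rho\leq2$, $d\leq g-1$ and $g\geq25000$, then $\ZZ\cap\mg$ and $\ZZ\cap\K$ have codimension at least $4$ in $\mg$ and in $\K$ respectively.
\end{enumerate}
\end{thm}

We first record what the definition means for $\G$.

\begin{lemma}\label{L:smooth}
The set $\ZZ$ is closed, and over $\I\setminus\ZZ$ the following hold.
\begin{enumerate}[(i)]
\item Near the fiber over $(X,F)\in\Jb$, the stack $\G$ is the pull-back of $\{(\varphi,V):V\subseteq\ker\varphi\}$ under a smooth map $\Jb\to\Hom(H^0(F),H^1(F))$. In particular it is smooth of dimension $3g-3+\rho$.
\item The part of $\G$ over $\K\setminus\ZZ$ has dimension at most $\dim\K+\rho$.
\end{enumerate}
\end{lemma}
\begin{proof}
The curves are Gorenstein, so the sheaves $\mathcal Hom(F,\omega_X)$ form a flat family. Locally on $\Jb$, the spaces $H^0(F)$ and $\Hom(F,\omega_X)$ are therefore kernels of maps of vector bundles, and \eqref{E:obs} is a closed condition. The triples $(X,F,[Q])$ thus form a proper family over $\I$, and $\ZZ$ is closed.

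Reglue $(X,F)$ around a smooth point by $1+\epsilon(a\partial+b)$, where $a,b$ are Laurent series. The derivative of the complex $E_0\to E_1$ along this deformation is the map $H^0(F)\to H^1(F)$ that corresponds to $u\otimes t\mapsto\Res\, t(au'+bu)$. A tensor killed by all these functionals satisfies \eqref{E:obs}. So for $X\notin\ZZ$ these derivatives span $\Hom(H^0(F),H^1(F))$, which gives (i). These deformations change neither $X$ nor $F$ near the singular points. Hence the same argument applies on each of the two smooth strata of $\Jb_\K$, where $F$ is or is not locally free. This gives (ii).
\end{proof}

\begin{lemma}\label{L:class}
An irreducible closed subvariety $Z$ of $\mg$ or of $\M_{g,1}$ of codimension $k\leq g-3$ has a nonzero class in $H^{2k}$.
\end{lemma}
\begin{proof}
A subvariety of $\M_{g,1}$ is either generically finite over its image in $\mg$, or is the full preimage of that image. Pushing forward $[Z]$ or $\psi\cdot[Z]$ reduces us to $Z\subset\mg$.

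If $[Z]=0$, then the class of the closure $\overline Z\subset\overline\M_g$ is pushed forward from the normalization of the boundary \cite{Del}, where $\lambda_g\lambda_{g-1}$ vanishes \cite{Fab}. So it suffices to prove that
\begin{equation}\label{E:pos}
\int_{\overline Z}\lambda_g\lambda_{g-1}\,\eta^{g-2-k}>0
\end{equation}
for an ample class $\eta$, represented by a K\"ahler form. Let $\mathbb E$ be the Hodge bundle. Since $c(\mathbb E)c(\mathbb E^\vee)=1$, the class $\lambda_g\lambda_{g-1}$ is the push-forward of $\xi_1^{2g-1}\xi_2^{2g-2}$ from the fiber square of $\operatorname{Proj}\Sym\mathbb E$, where the $\xi_i$ are the two hyperplane classes. The Hodge metric represents the $\xi_i$ by semipositive forms. It is good in the sense of \cite{Mum}, so \eqref{E:pos} is the integral of the resulting semipositive form over the smooth locus of $Z$. We need one point where this form is nonzero.

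Let $C\in Z$ be general, hence not hyperelliptic, and let $N\subset H^0(2K_C)$ be the conormal space of $Z$. The metric identifies a point over $C$ with a pair of lines $[\omega_1],[\omega_2]$ in $H^0(K_C)$. By Griffiths' curvature formula, $\xi_i$ is the sum of the Fubini--Study form on the $i$-th factor and of the form $v\mapsto\|v\cup\omega_i\|^2$ on $T_CZ\subset H^1(T_C)$. The kernel of the latter is the annihilator of $\omega_iH^0(K_C)$. The product is therefore nonzero as soon as $\omega_1H^0(K_C)+\omega_2H^0(K_C)$ has dimension $2g-1$ and meets $N$ trivially.

Let $D$ be a general effective divisor of degree $g-2$, and let $\omega_1,\omega_2$ be a basis of $H^0(K_C-D)$. By the base point free pencil trick, the above sum is $H^0(2K_C-D)$, of dimension $2g-1$. It meets $N$ trivially because $D$ is general and $\dim N\leq g-2$.
\end{proof}

We now construct unobstructed curves. Consider a smooth curve $C$ with an embedded closed unit disc $\Delta$ and coordinate $z$, in one of two cases.
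\begin{enumerate}[(a)]
\item $C$ has genus $3$. We put $h=3$.
\item The hypotheses of Theorem \ref{T:obs}(ii) hold. Either $C$ has genus $11$, or $C$ has genus $10$ and carries a point $q\notin\Delta$. We put $h=11$.
\end{enumerate}
Let $n=g-h$. Let $X_\varepsilon\in\I$ be the curve with normalization $C$ that has cusps at $z=\varepsilon,2\varepsilon,\dots,n\varepsilon$, and at $q$ if $q$ is present.

\begin{prop}\label{P:cusps}
If $(C,\Delta,q)$ varies in a compact family, then $X_\varepsilon$ is unobstructed for all members of the family and all sufficiently small $\varepsilon>0$.
\end{prop}
\begin{proof}
Suppose not. Then there are convergent data $(C_i,\Delta,q_i)\to(C,\Delta,q)$, numbers $\varepsilon_i\to0$, and sheaves $F_i$ on $X_{\varepsilon_i}$ with obstructions $Q_i$.

\smallskip
\underline{Step 1}: an integral operator. A sheaf $F$ as above is a subsheaf of the direct image of a line bundle $L$ of degree $d$ on the normalization, of colength one at each cusp. In a coordinate $y$ centered at a cusp and a suitable trivialization of $L$, the stalk of $F$ is $\CC+y^2\OO$ or $y\OO$. A local section of $\mathcal Hom(F,\omega)$ is a meromorphic section $t$ of $K\otimes L^{-1}$ with $\Res t\phi=0$ for all $\phi\in F$. In the two cases, the possible orders of $t$ are $-2,0,1,\dots$ and $-1,0,1,\dots$. Consequently:
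\begin{equation}\label{E:wr}
\begin{gathered}
\text{at a cusp, the Wronskian of $k$ sections of $F$ has order $\geq k-1$,}\\
\text{and that of $k$ sections of $\mathcal Hom(F,\omega)$ has order $\geq-k-1$.}
\end{gathered}
\end{equation}

Given an obstruction $Q=\sum u_j\otimes t_j$, put
$$T\phi:=\sum_j u_j\int t_j\phi .$$
We claim that $T$ preserves the stalk of $F$ at each cusp, for any choice of primitives. If the stalk is $y\OO$, the primitives are holomorphic and the claim is clear. Otherwise they have at most simple poles, and \eqref{E:obs} gives
$$(T\phi)'=\sum_j u_j'\int t_j\phi,\qquad (T\phi)''=\sum_j u_j''\int t_j\phi .$$
So $(T\phi)''$ has at most a simple pole, which forces $T\phi$ to be holomorphic. Since $u_j'(0)=0$, we also get $(T\phi)'(0)=\Res\,(T\phi)''=0$. This proves the claim.

\smallskip
\underline{Step 2}: passage to the limit. After extracting a subsequence, $L_i$ converges to a line bundle $L$ on $C$, together with trivializations on $\Delta$. The spaces $H^0(F_i)$ and $\Hom(F_i,\omega)$ have constant dimensions $v\geq r+1$ and $w=v+g-1-d\geq s$. They converge to spaces
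$$V\subset H^0(C,L),\qquad W\subset H^0\big(C,K\otimes L^{-1}(2n\cdot 0+2q)\big),$$
where $0$ is the center of $\Delta$. After rescaling, $Q_i$ converges to a nonzero $Q\in V\otimes W$ that satisfies \eqref{E:obs}.

The space $\Lambda_i=\Gamma(\Delta,F_i)$ has codimension $n$ in $\OO(\Delta)$ and contains the ideal generated by $\prod_l(z-l\varepsilon_i)^2$. It is thus determined by a subspace of the polynomials of degree less than $2n$. So we may assume that $\Lambda_i$ converges to a subspace $\Lambda\supset z^{2n}\OO(\Delta)$ of codimension $n$. The elements of $\Lambda$ are exactly the limits of elements of the $\Lambda_i$. Computing on a fixed circle around $0$, we obtain in the limit
$$V\subset\Lambda,\qquad \Res_0(W\cdot\Lambda)=0,\qquad T\Lambda\subset\Lambda,$$
where $T$ is now the operator attached to $Q$. As $V\subset\Lambda$, we may use primitives without constant term.

Let $S\subset\Z$ and $I\subset S$ be the sets of orders at $0$ of the nonzero elements of $\Lambda$ and of $V$. Let $J$ be the set of integers $b$ such that $W$ has an element of order $-1-b$. Then $|I|=v$, $|J|=w$ and $J\cap S=\emptyset$. Choose bases $u_a=z^a+\cdots$ of $V$ and $t_b=(z^{-1-b}+\cdots)\,dz$ of $W$. The differential $u_at_b$ has order $a-b-1$ at $0$, and its only other possible pole is a double one at $q$. Therefore
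\begin{equation}\label{E:inv}
a-b\leq 2h-1\qquad\text{for all } a\in I,\ b\in J .
\end{equation}

\smallskip
\underline{Step 3}: counting zeros. Write $Q=\sum q_{ab}\,u_a\otimes t_b$, let $\sigma=\min\{a-b:q_{ab}\neq0\}$, and put
$$R(x)=\sum_{a-b=\sigma}\frac{q_{ab}}{x-b}.$$
Let $N$ be the number of poles of $R$. The lowest terms of \eqref{E:obs} give $\sum q_{ab}=\sum a\,q_{ab}=0$, both sums being over $a-b=\sigma$. So $R$ vanishes to order at least $3$ at infinity. Hence $N\geq3$, and $R$ has at most $N-3$ finite zeros.

If $\phi=z^k+\cdots$ lies in $\Lambda$, then $T\phi=R(k)z^{k+\sigma}+\cdots$. So every $k\in S$ with $k+\sigma\notin S$ is a zero of $R$. The set $S$ is bounded below and contains all large integers. The number of such $k$ is therefore $|P|-\sigma$, where
$$P=\{b\in\Z\setminus S: b+\sigma\in S\}.$$
All the poles of $R$ lie in $P$. We conclude that
\begin{equation}\label{E:count}
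0\leq |P|-N\leq\sigma-3 .
\end{equation}

In case (a), let $b_1<b_2<b_3$ be poles of $R$ and let $a=b_3+\sigma$. The three holomorphic differentials $u_at_{b_l}$ have distinct orders at $0$, all at least $\sigma-1\geq2$. This is impossible in genus $3$.

\smallskip
\underline{Step 4}: case (b). Here $v\leq w$ and $vw\geq g-2=n+h-2$, so $w\geq154$. Choose an integer $\gamma$ such that exactly $v$ elements of $I\cup J$ are smaller than $\gamma$. The sets $I\cap[\gamma,\infty)$ and $J\cap(-\infty,\gamma)$ have the same size $e$. If $e>0$, then by \eqref{E:inv} they lie in one interval of $2h$ integers, so their sums differ by at most $e(2h-e)\leq h^2$. Hence
$$\max I\leq\gamma+2h-2,\qquad \sum_{a\in I}a\leq v\gamma-\binom{v+1}2+h^2,\qquad \sum_{b\in J}b\geq w\gamma+\binom w2-h^2 .$$

By \eqref{E:wr}, the Wronskian of $W$ has order at least $-n(w+1)$ at $0$. This says that $\sum_Jb\leq n(w+1)-\binom{w+1}2$. So $\gamma\leq n-w+(n+h^2)/w$. Since $n+h^2<(v+1)w$, we get $\gamma\leq n+v-w$.

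Now let $\phi\in\Lambda$ have order $k\notin I$. By \eqref{E:wr}, the Wronskian of $V+\CC\phi$ has order at least $nv$ at $0$. This says that $k+\sum_Ia\geq nv+\binom{v+1}2$. Therefore
$$k-\gamma\geq nv+v(v+1)-(v+1)\gamma-h^2\geq(v+1)w-n-h^2\geq w+h-2-h^2\geq42 .$$
Since $\max I\leq\gamma+20$, none of the $21$ integers $\gamma+21,\dots,\gamma+41$ lies in $S$. By \eqref{E:inv} and \eqref{E:count} we have $3\leq\sigma\leq21$. So every residue class modulo $\sigma$ contains an element of $P$ that is larger than $\max I$. Such an element is not a pole of $R$. Thus $|P|-N\geq\sigma$, which contradicts \eqref{E:count}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:obs}]
Every homology class of $\Gamma^0_3$, $\Gamma^0_{11}$ or $\Gamma^1_{10}$ is carried by a compact family of data $(C,\Delta)$ or $(C,\Delta,q)$. Fix $\varepsilon$ as in Proposition \ref{P:cusps}. Smooth the $n$ cusps inside $\Delta$ slightly, in the same way for all members of the family. As $\ZZ$ is closed, the resulting family in $\mg$ or in $\K$ avoids $\ZZ$. Topologically it is obtained by gluing in a fixed surface of genus $n$.

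It follows that the class of every component of $\ZZ\cap\mg$ or of $\ZZ\cap\K$ vanishes on the homology of the corresponding mapping class group. By Fact \ref{F:Mg}(i)--(ii), this class is zero if the codimension is at most $1$ in case (a), or at most $3$ in case (b). Lemma \ref{L:class} shows that there are no such components. Finally, the curves with automorphisms have codimension $g-2\geq2$.
\end{proof}

\section{The Picard group for $\rho\geq3$}\label{S:large}

We first reduce Theorem \ref{T:A}, for every $\rho$, to the case $d\leq g-1$. We then prove it for $\rho\geq3$.

\begin{lemma}\label{L:reduce}
It suffices to prove Theorem \ref{T:A} for $d\leq g-1$, that is, for $s\geq r+1$.
\end{lemma}
\begin{proof}
Suppose that $s\leq0$. The locus in $\G_U$ where $L$ is nonspecial is a twisted Grassmann bundle over an open subset of the universal Jacobian. By Fact \ref{F:MV}, all its line bundles are tautological. By Lemma \ref{L:smooth}(i), its complement has codimension at least $1-s$. If $s=0$, that complement is empty or irreducible, since an open dense part of it is a Grassmann bundle over an open subset of a symmetric power of the universal curve. By Lemma \ref{L:smooth}(i) again, it is the reduced zero locus of the determinant of $E_0/\mathcal V\to E_1$, which is a section of $\det\mathcal V\otimes d_p(\mathcal L)^{-1}$. So the theorem holds for $s\leq0$.

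Suppose that $1\leq s\leq r$. Serre duality preserves $\rho$ and $U$. It identifies the loci of complete series in $\G^r_d$ and in $\G^{s-1}_{2g-2-d}$. By Lemma \ref{L:smooth}(i), their complements over $U$ have codimension at least $s+1$ and $r+2$. The identification preserves tautological line bundles, by Fact \ref{F:MV} and the formula $d_p(\mathcal L)=\det H^0(L)\otimes\det H^0(K\otimes L^{-1})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:A} for $\rho\geq3$]
Let $d\leq g-1$ and $C\in U$. In degrees at most $3$, the integral cohomology of $\GG_C$ is $H^*(\Pic^d(C),\Z)[c_1(\mathcal V)]$, and so is that of the Grassmann bundle in Fact \ref{F:FL}. Therefore $H^i(\GG_C,\G_C;\Z)=0$ for $i\leq3$. By proper base change, $H^i(\GG_U,\Z)\cong H^i(\G_U,\Z)$ for $i\leq2$. In particular the smooth variety $\G_U$ is irreducible.

The Leray spectral sequence over $U$ and Fact \ref{F:Mg}(i) give $H^1(\GG_U)=0$ and
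$$\dim H^2(\GG_U)\leq h^2(U)+h^1(U,\HH)+h^0\big(U,\textstyle\bigwedge^2\HH\oplus\Q\big)=1+0+2 .$$
By Fact \ref{F:MV} and Theorem \ref{T:obs}(i), $\Pic(\GG_U)$ is the weight zero part of the free group on the line bundles \eqref{E:taut}. It has rank $3$. Fact \ref{F:top}(ii) now shows that $\Pic(\GG_U)=H^2(\GG_U,\Z)$, and that $\Pic(\G_U)$ injects into the same group. Hence $\Pic(\GG_U)\cong\Pic(\G_U)$.
\end{proof}

If $r=0$ and $\rho\leq2$, then $\G$ is the $\rho$-th symmetric power of the universal curve, and Theorem \ref{T:A} follows from Fact \ref{F:Mg}(i). (For $\rho=2$, the classes $\sB$ and $\sA+\sB$ pull back to $\psi_1+\psi_2$ and to twice the diagonal.) Until the end of Section \ref{S:small} we therefore make the following

\begin{ass}\label{A:small}
$0\leq\rho\leq2$, $\ 2\leq r+1\leq s$ and $g\geq25000$.
\end{ass}

Then $r<\sqrt g$ and $d>g/2$, so $d-4r$ is larger than all the constants that occur below.

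\section{Extending cohomology classes}\label{S:ext}

The next result allows us to extend classes across the obstructed locus, however large the fibers of $\pi$ may be there.

\begin{thm}\label{T:depth}
On $\I_1$ we have $R\pi_*\Q_{\G}[3g-3]\in\pD$.
\end{thm}
\begin{proof}
The statement is \'etale local. So we work over an affine chart $T$ of $\I_1$ that carries $m\gg0$ disjoint sections $P_1,\dots,P_m$ through the smooth locus. Let $F$ be a universal sheaf, and put $D=\sum P_i$ and $v=r+1$. On $\Jb_T$ consider
$$\ev:E=p_*F(D)\longrightarrow N=\textstyle\bigoplus_iN_i,\qquad N_i=F(D)|_{P_i}.$$
The rank of $E$ is $e=m+d-g+1\leq m$. The variety $G=\Gr(v,E)$ is smooth of dimension $3g-3+\rho+vm$, and it is flat and proper over $T$. Hence $R\pi_*\Q_G[3g-3]\in\pD$. Inside $G$, the locus $\G_T$ is defined by $\ev|_V=0$. Let $K$ be the direct image with compact supports on $T$ of the constant sheaf of $G\setminus\G_T$. By the localization triangle, it suffices to show that
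\begin{equation}\label{E:K}
K[3g-3+\rho+1]\in\pD .
\end{equation}

Following \cite{FL}, consider
$$A=\{(F,V,\varphi:N\to V):\tr(\ev\circ\varphi)=1\}\longrightarrow A'=\{(F,\varphi:N\to E):\tr(\ev\circ\varphi)=1\}.$$
The variety $A$ is a bundle of affine spaces of dimension $vm-1$ over $G\setminus\G_T$. So the complex in \eqref{E:K} is the direct image with compact supports of $\Q_A[\dim A]$.

\smallskip
\underline{Claim}: there is a proper map $A'\to A''$, with $A''$ affine over $T$, whose fibers are finite over smooth curves and have dimension at most $1$ over singular ones.

The bundle of lines in $E\otimes N_i^{-1}$ is the relative Hilbert scheme of $d+m$ points \cite{AK}. Its $\OO(1)$ is the line bundle of the divisor of subschemes that contain $P_i$. This is the pull-back of an ample line bundle under the Hilbert--Chow morphism. For a curve with at most one node or cusp, the fibers of that morphism have dimension at most $1$, and for a smooth curve they are points. The sections of a power of these bundles, for all $i$, give sections without common zero of a power of $\OO(1)$ on the bundle $\PP$ of lines in $\Hom(N,E)=\bigoplus_i E\otimes N_i^{-1}$. On a fiber of the morphism that they define, some component $\varphi_i$ vanishes nowhere. The projection of this fiber to the $i$-th Hilbert scheme is affine and proper, hence finite, and it lands in finitely many Hilbert--Chow fibers. Finally, $A'$ is the complement in $\PP$ of the zero locus of a section of $\OO(1)$. Taking the Stein factorization proves the claim.

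\smallskip
The locus in $A$ where $\varphi$ has rank $v-k$ has codimension at least $k(m-v+k)$, and one more over singular curves. Along it the fibers of the proper map $A\to A'$ are Grassmannians of dimension $k(e-v)$. So the part of $A\times_{A''}A$ where the two ranks are $v-k$ and $v-k'$, with $k\geq k'$, has dimension at most
$$\dim A-k(m-v+k)+k'(e-v)\leq\dim A .$$
Thus $A\to A''$ is semismall, and the direct image of $\Q_A[\dim A]$ on $A''$ is perverse. The direct image with compact supports under the affine map $A''\to T$ preserves $\pD$ \cite[\S4.1]{BBD}. This proves \eqref{E:K}.
\end{proof}

By Theorem \ref{T:obs}(ii), a component of $\ZZ\cap\I_1$ of codimension at most $3$ meets neither $\mg$ nor $\K$. Let $\B$ be the complement of these components in $\I_1$. Then $\B$ contains $\mg$ and $\K$, and $\ZZ\cap\B$ has codimension at least $4$.

\begin{cor}\label{C:ext}
The variety $\G_U$ is irreducible, we have $H^2(\G_{\mg})\cong H^2(\G_U)$, and for $i\leq2$ the restriction $W_iH^i(\G_\B)\to W_iH^i(\G_U)$ is surjective.
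\end{cor}
\begin{proof}
For a small dense open $U'\subseteq U$, the variety $\G_{U'}$ is connected, by \cite{FL} if $\rho>0$ and by \cite{EH87} if $\rho=0$. By Theorem \ref{T:depth} and Fact \ref{F:top}(iii), $H^0(\G_U)$ injects into $H^0(\G_{U'})$. So the smooth variety $\G_U$ is irreducible. The same results with $c=4$ give $H^2(\G_{\mg})\cong H^2(\G_U)$, and $H^i(\G_\B)\cong H^i(\G_{\B\setminus\ZZ})$ for $i\leq2$. As $\G_{\B\setminus\ZZ}$ is smooth, we conclude by Fact \ref{F:top}(i).
\end{proof}

\section{Linear series on double covers}\label{S:double}

In this section and the next, cohomology has real coefficients. Our goal is to show that every class is numerically tautological, in the following sense.

Fix a hyperelliptic curve $C_\circ$ of genus $g$. If $(M,V_1)$ is a pencil on a curve and $D$ is an effective divisor, we write $rM+D$ for the series $\Sym^rV_1\subset H^0(M^r)$ with $D$ added to its base locus. The series $rg^1_2+D$ define a map
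$$\iota:\Sym^{d-2r}C_\circ\longrightarrow\G .$$

\begin{thm}\label{T:num}
Let $\alpha\in W_2H^2(\G_\B)$.
\begin{enumerate}[(i)]
\item There is a tautological class $\tau$ with $\iota^*(\alpha-\tau)=0$. The classes $\iota^*\sA$ and $\iota^*\sB$ are independent.
\item If $\iota^*\alpha=0$, then there is $b\in H^2(\B)$ such that $\pi_!\big((\alpha-b)\beta\big)$ restricts to zero on $\mg$ and on $\K$, for every $\beta\in H^*(\G_\B)$ of degree at most $2\rho+2$.
\end{enumerate}
\end{thm}

\begin{proof}[Proof of Theorem \ref{T:num}(i)]
We have $H^2(\Sym^{d-2r}C_\circ)=\bigwedge^2H^1(C_\circ)\oplus\R x$, where $x$ is the class of the divisors through a given point. The map $\iota$ exists over the whole hyperelliptic locus, whose monodromy is Zariski dense in the symplectic group \cite{ACa}. So $\iota^*\alpha$ is a combination of $x$ and the theta class $\theta$. The K\"unneth decomposition of the universal divisor \cite[Chap.~VIII]{ACGH} gives $\iota^*\sA=2dx-2\theta$ and $\iota^*\sB=(2g-2)x$.
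\end{proof}

From now on we assume that $\iota^*\alpha=0$. We propagate this vanishing first to tetragonal curves and then to double covers.

Let $\T=\G^1_4$ be the stack of pencils of degree $4$ on smooth curves of genus $g$, with base points allowed. It is smooth and irreducible (\cite{AC81}, \cite[Chap.~XXI]{ACG}). Put $j=d-4r$.

\begin{lemma}\label{L:tetra}
The pull-back of $\alpha$ under the map $\Sym^j(\C_\T/\T)\to\G$, $(M,D)\mapsto rM+D$, comes from $H^2(\T)$.
\end{lemma}
\begin{proof}
Over the pencils $g^1_2+x_1+x_2$ on $C_\circ$, the map factors through $\iota$, so the class vanishes there. As $\T$ is connected, it vanishes on every fiber. It therefore defines an element $u\in H^1(\T,\HH)$ in the Leray spectral sequence, and we must show that $u=0$. Pulling back along $x\mapsto jx$, we see that $ju$ is the element defined by a class in $W_2H^2(\C_\T)$ of degree zero on the fibers.

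A general tetragonal curve is the zero locus of a section of a fixed globally generated bundle of rank two on a fixed $\PP^2$-bundle $\PP(E)\to\PP^1$, and $\OO_{\PP(E)}(1)$ restricts to $K\otimes M^2$ (\cite{CE}, \cite[\S4]{DP}). Let $\Omega$ be the variety of sections with smooth zero locus. It dominates $\T$, and $\C_\Omega$ is open in a vector bundle over $\PP(E)$. By Fact \ref{F:top}(i), $W_2H^2(\C_\Omega)$ is spanned by the classes of $K$ and $M$, modulo classes from $\Omega$. The image of $\pi_1(\Omega)$ has finite index in $\pi_1(\T)$, so $H^1(\T,\HH)$ injects into $H^1(\Omega,\HH)$. Hence $u$ is a multiple of the element $u_0$ defined by $(2g-2)M-4K$.

Restrict to the curve $C_\circ\to\T$ given by $x_1\mapsto g^1_2+x_1+x_2$. There $u$ vanishes, whereas $u_0$ is $2g-2$ times the $H^1\otimes H^1$ component of the diagonal. So $u=0$.
\end{proof}

Let $\Y$ be the stack of double covers $f:X\to C_0$, with $C_0$ smooth of genus $7$ and $X\in\B$. Such a cover is given by a line bundle $N$ of degree $g-13$ on $C_0$ and a section of $N^2$. The section has at most one multiple zero, which is double or triple. So $\Y$ is open in a vector bundle over the Picard stack of the universal curve of genus $7$. It is smooth and connected, and the family of the curves $X$ is versal for its singularities. Let $\Y^{\rm sm}$ and $\Y^{\rm cu}$ be the loci where $X$ is smooth and cuspidal.

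\begin{lemma}\label{L:detect}
For $i\leq4$, the maps $H^i(\mg)\to H^i(\Y^{\rm sm})$ and $H^i(\K)\to H^i(\Y^{\rm cu})$ are injective.
\end{lemma}
\begin{proof}
After ordering the branch points $p_1,\dots,p_n$ of the normalization of $X$, both stacks become proper and quasi-finite over $\M_{7,n}$. The canonical class of that normalization is the pull-back of $K_{C_0}+\frac12\sum p_l$. So $\kappa_i$ pulls back to $2\kappa_i$ plus a multiple of $\sum_l\psi_l^i$. On $\K\cong\M_{g-1,1}$, the class $\psi$ pulls back to $\psi_1/2$, where $p_1$ is the triple zero. By Fact \ref{F:Mg}(ii), these pull-backs satisfy no polynomial relation in degree at most $4$.
\end{proof}

For $r\leq k\leq d/2$, let $\cP_k\to\Y$ be the proper stack with fibers
$$G^r_k(C_0)\times\Hilb^{d-2k}(X).$$
It maps to $\G_\Y$ by sending $(M,V_0,D)$ to the sheaf $f^*M\otimes\mathcal Hom(\mathcal I_D,\OO_X)$ with the sections $f^*V_0$.

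\begin{lemma}\label{L:cover}
The images of the $\cP_k$ cover $\G_\Y$.
\end{lemma}
\begin{proof}
Let $(F,V)$ be a series on $X$. The bundle $f_*F$ has rank $2$ and degree $d-g+13\leq12$. If $V$ generated it generically, this degree would be nonnegative and we would have $h^0(F)\leq14$. Then $r+1\leq14$ and $s\leq26$, which contradicts $(r+1)s\geq g-2$. So $V\subset H^0(M)$ for a line subbundle $M\subset f_*F$. Since $X$ is Gorenstein, the adjoint injection $f^*M\to F$ identifies $F$ with $f^*M\otimes\mathcal Hom(\mathcal I_D,\OO_X)$ for some $D$.
\end{proof}

\begin{prop}\label{P:Pk}
There is a class $c\in H^2(\Y)$ such that $\alpha-c$ pulls back to zero on every $\cP_k$.
\end{prop}
\begin{proof}
Put $k_0=2r+13$.

\smallskip
\underline{Step 1}: over $\Y^{\rm sm}$, the pull-back of $\alpha$ to $\cP_{k_0}$ comes from the base. Here $\cP_{k_0}\to\Y^{\rm sm}$ is smooth and projective, because $G^r_{k_0}(C_0)$ is a Grassmann bundle over $\Pic^{k_0}(C_0)$. Fix a hyperelliptic $C_0$, and let $\Y_0$ be the fiber of $\Y^{\rm sm}\to\M_7$ over it. The map
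$$\Sym^{13}C_0\to G^r_{k_0}(C_0),\qquad D_0\mapsto rg^1_2+D_0,$$
is bijective on $H^1$ and injective on $H^2$. The family over $\Y_0$ with fibers $\Sym^{13}C_0\times\Sym^{d-2k_0}X$ maps to $\G$ by $(D_0,D)\mapsto r\,f^*g^1_2+f^*D_0+D$. By Lemma \ref{L:tetra}, the pull-back of $\alpha$ to this family comes from $\Y_0$.

It follows that $\alpha$ vanishes on the fibers of $\cP_{k_0}$ over $\Y_0$, hence on all its fibers over $\Y^{\rm sm}$. It also follows that the resulting element
$$u\in H^1(\Y^{\rm sm},\HH_0\oplus\HH_0\oplus\HH^-)$$
restricts to zero on $\Y_0$. Here $\HH_0$ has fibers $H^1(C_0)$, and $\HH^-$ is the anti-invariant part of $H^1(X)$. The covering involution is a central automorphism of every point of $\Y^{\rm sm}$ and acts by $-1$ on $\HH^-$, so $H^1(\Y^{\rm sm},\HH^-)=0$. The map $\Y^{\rm sm}\to\M_7$ is a topological fiber bundle with connected fibers. So the kernel of $H^1(\Y^{\rm sm},\HH_0)\to H^1(\Y_0,\HH_0)$ is $H^1(\M_7,\HH_0)=0$. Hence $u=0$.

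\smallskip
\underline{Step 2}: the same holds over $\Y$. The stack $\cP_{k_0}$ is smooth, and it is flat and projective over $\Y$ with integral fibers. Integration along the fibers against a power of a relatively ample class gives a retraction $H^2(\cP_{k_0})\to H^2(\Y)$. Subtracting from $\alpha$ its image under this retraction, we get a class that vanishes over $\Y^{\rm sm}$. Such a class is a combination of the divisors lying over $\Y\setminus\Y^{\rm sm}$, and these are pulled back from $\Y$. So $\alpha-c$ vanishes on $\cP_{k_0}$ for some $c\in H^2(\Y)$.

\smallskip
\underline{Step 3}: the other values of $k$. Let $\C_0\to\Y$ be the family of the curves $C_0$. Let $\mathcal Q_k\to\Y$ have fibers $G^r_k(C_0)\times\Hilb^{d-2k-2}(X)\times C_0$. There are closed embeddings
$$\cP_k\times_\Y\C_0\hookleftarrow\mathcal Q_k\hookrightarrow\cP_{k+1}\times_\Y\C_0 .$$
For $y\in C_0$, the first adds the Cartier divisor $f^*y$ to $D$, and the second adds $y$ as a base point of $V_0$. They induce the same map to $\G$. Also, pull-back from $\cP_k$ to $\cP_k\times_\Y\C_0$ is injective on cohomology. It therefore suffices to show that restriction to $\mathcal Q_k$ is injective on $H^2$, from the right for $k\geq k_0$ and from the left for $k<k_0$.

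For $k\geq k_0$, the right embedding is the inclusion of Grassmann bundles $\Gr(r+1,H^0(M))\subset\Gr(r+1,H^0(M(y)))$ over a common base, with $h^0(M)>r+1$. It is bijective on $H^2$.

For $k<k_0$, put $l=d-2k\geq5$. By proper base change, it is enough to see that the pair $(\Hilb^l(X),\Hilb^{l-2}(X)+f^*y)$ has no cohomology in degrees at most $2$. The embeddings given by different points $y$ are homotopic, so we may assume that $f^*y$ consists of smooth points. For a smooth point $P$, the complement of $\Hilb^{l-1}(X)+P$ in $\Hilb^l(X)$ is $\Hilb^l(X\setminus P)$. This is a local complete intersection of dimension $l$, proper over the affine variety $\Sym^l(X\setminus P)$ with fibers of dimension at most $1$. By Artin vanishing, its cohomology with compact supports is zero in degrees less than $l-1$. Applying this twice finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:num}(ii)]
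By Lemma \ref{L:cover}, the algebraic cycle $[\G_\Y]^{\rm vir}$ is the push-forward of a rational cycle on $\coprod\cP_k$. So Proposition \ref{P:Pk} gives $(\alpha-c)\cap[\G_\Y]^{\rm vir}=0$. Let $H$ be a relatively ample class on $\G_\B$. The number $\pi_!(H^\rho)$ is positive, and we put $b=\pi_!(\alpha H^\rho)/\pi_!(H^\rho)$. Then $b$ pulls back to $c$ on $\Y$. Hence $\pi_!((\alpha-b)\beta)$ pulls back to zero on $\Y$ for every $\beta$. If $\beta$ has degree at most $2\rho+2$, this class has degree at most $4$, and Lemma \ref{L:detect} applies.
\end{proof}

\section{The Picard group for $\rho\leq2$}\label{S:small}

It remains to turn the numerical statement of Theorem \ref{T:num} into a vanishing statement. We say that a class in $W_2H^2(\G_\B,\R)$ has \emph{type $(1,1)$} if it lies in the step $F^1$ of the Hodge filtration.

\begin{prop}\label{P:index}
Let $\alpha$ and $b$ be as in Theorem \ref{T:num}(ii), with $\alpha$ of type $(1,1)$. Then $\alpha-b$ restricts to zero on $\G_U$.
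\end{prop}
\begin{proof}
Put $\alpha'=\alpha-b$. It has type $(1,1)$, because $H^2(\B)$ is spanned by $\lambda$ and the class of the boundary.

Let $\M^+\subset\overline\M_g$ be the union of $\mg$ and the open part $\M_{g-1,1}\times\M_{1,1}$ of $\Delta_1$. Replacing elliptic tails by cusps defines a morphism $\M^+\to\B$ \cite{HH}, which on the boundary is the projection to $\K$. Let $\beta$ have degree at most $2\rho+2$. The pull-back of $\pi_!(\alpha'\beta)$ to $\M^+$ vanishes on $\mg$, so it is the Gysin image of a class $e\in H^{\leq2}(\M_{g-1,1})$. Its restriction to the boundary is $-\psi e$, and this vanishes too. By Fact \ref{F:Mg}(ii) we get $e=0$. Thus
\begin{equation}\label{E:plus}
\pi_!(\alpha'\beta)=0\quad\text{on }\M^+ .
\end{equation}

Take a general surface section of $M_g^{\rm Sat}$ and let $S$ be its preimage in $\overline M_g$. By Fact \ref{F:Mg}(iii) and Theorem \ref{T:obs}(ii), $S$ is a smooth projective surface in the coarse space of $\M^+$. It is the union of an open subset $S^\circ\subset U$ and finitely many general fibers of $\M_{g-1,1}\times\M_{1,1}\to\M_{g-1}\times\M_{1,1}$. The corresponding curves of $\B$ have no automorphisms, so we get a morphism $S\to\B$.

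The variety $\G_{S^\circ}$ is smooth by Bertini's theorem, and it is connected by Theorem \ref{T:depth} and Fact \ref{F:top}(iv). By Lemma \ref{L:smooth}(ii), its complement in $\G_S$ has dimension at most $\rho+1$. So $\G_S$ is irreducible of dimension $\rho+2$, and its virtual class is its fundamental class.

Choose a very ample class $\eta=H+H_S$ on $\G_S$, where $H$ comes from $\G_\B$ and $H_S$ from $S$. Expanding the powers of $\eta$ and using \eqref{E:plus}, we find
$$\int_{\G_S}\alpha'\,\eta^{\rho+1}=\int_{\G_S}\alpha'^{\,2}\,\eta^{\rho}=0 .$$
Let $\Sigma\subseteq\G_S$ be the surface cut out by $\rho$ general divisors of class $\eta$. On a resolution of $\Sigma$, the real $(1,1)$-class $\alpha'$ has square zero and is orthogonal to $\eta$, while $\eta^2>0$. By the Hodge index theorem it is zero. In particular $\alpha'$ vanishes on the smooth surface $\Sigma\cap\G_{S^\circ}$. Finally, both maps
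$$H^2(\G_U)\longrightarrow H^2(\G_{S^\circ})\longrightarrow H^2(\Sigma\cap\G_{S^\circ})$$
are injective by Fact \ref{F:top}(iv), applied to $R\pi_*\Q$ on $U$ and to the constant sheaf on $\G_{S^\circ}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:A} for $\rho\leq2$]
By Section \ref{S:large} we may make Assumption \ref{A:small}. The variety $\G_U$ is smooth and irreducible by Lemma \ref{L:smooth} and Corollary \ref{C:ext}. By the same corollary, the first Chern class of a line bundle on $\G_U$ extends to a class of type $(1,1)$ on $\G_\B$. By Theorem \ref{T:num} and Proposition \ref{P:index}, it is the sum of a tautological class and a class from $H^2(\mg)=\R\,\sC$. Being rational, it is a rational combination of $\sA,\sB,\sC$.

These three classes are independent in $H^2(\G_U)\cong H^2(\G_{\mg})$. Indeed, $\iota^*\sA$ and $\iota^*\sB$ are independent, $\iota^*\sC=0$, and $\pi_!(\sC H^\rho)$ is a nonzero multiple of $\kappa_1$.

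By Fact \ref{F:top}(ii), it remains to show that a smooth projective compactification of $\G_U$ carries no holomorphic $1$-form $\zeta\neq0$. By Corollary \ref{C:ext}, the class of $\zeta$ extends to a class $a\in F^1W_1H^1(\G_\B,\CC)$. The class $\iota^*a\in H^1(C_\circ,\CC)$ is invariant under the hyperelliptic monodromy, so it is zero. Hence the real class $\alpha=\sqrt{-1}\,a\bar a$ has type $(1,1)$ and satisfies $\iota^*\alpha=0$ and $\alpha^2=0$. Apply Theorem \ref{T:num}(ii) with $\beta=(\alpha+b)H^\rho$. This gives $b^2=0$ on $\mg$, hence $b=0$ on $\mg$ by Fact \ref{F:Mg}(ii). By Proposition \ref{P:index}, the form $\sqrt{-1}\,\zeta\wedge\bar\zeta$ is exact on $\G_U$.

On the other hand, by Fact \ref{F:Mg}(iii) there is a complete curve in $\G_U$ through a general point with a general tangent direction. The integral of $\sqrt{-1}\,\zeta\wedge\bar\zeta$ over such a curve is positive, a contradiction.
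\end{proof}

\section{Relation with the Hilbert scheme}\label{S:Hilb}

We now pass from linear series to embedded curves. The Hilbert scheme of smooth nondegenerate curves in $\PP^r$ is a $\mathrm{PGL}_{r+1}$-torsor over the open substack of very ample series in $\G$. On it $\xi$ becomes the hyperplane class.

\begin{proof}[Proof of Theorem \ref{T:B}]
Over $U$, the variety $\cH_{d,g,r}$ is a $\mathrm{PGL}_{r+1}$-torsor over an open subset of the smooth variety $\G_U$. Since $\Pic(\mathrm{PGL}_{r+1})$ is finite, its rational Picard group is a quotient of $\Pic(\G_U)\otimes\Q$. Every divisor that does not meet this open subset is contracted, because $U$ is big. Now apply Theorem \ref{T:A}(i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:C}]
Here $s=2$. So the complete series in $\G^r_d$ are residual to complete pencils of degree $k$. They form an open subset of $\G^1_k$, which is irreducible of dimension $3g-3$ \cite{AC81}. Let $\cP\subset\G^r_d$ be the closure of this locus. It is the component that dominates $\mg$.

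\smallskip
\underline{Step 1}: a family of dimension $3g-4$. Let $5\leq m\leq k/2$. Let $C$ be a general $m$-gonal curve with pencil $g^1_m$, let $D$ be a general effective divisor of degree $k-2m$, and put $M=2g^1_m+D$. Pflueger's bound \cite[Thm.~1.1]{Pfl} gives
$$\dim W^3_{k+2}(C)\leq\max_{0\leq l\leq3}\big(\rho(g,3-l,k+2)-lm\big),$$
where a negative value means that the locus is empty. The terms with $l\leq2$ are negative, and the last one is $k+2-3m$. Since $k+4-3m<k-2m$, we have $h^0(M+x+y)=h^0(M)=3$ for all $x,y\in C$. Therefore $L=K_C-M$ is very ample, with $h^0(L)=r+2$. As $r\geq3$, a general hyperplane $V\subset H^0(L)$ is very ample too. The series $(C,L,V)$ obtained in this way form an irreducible family $\mathcal D_m$ of dimension
$$(2g+2m-5)+(k-2m)+(k-1)=3g-4 .$$
Its image in $\mg$ is dense in the $m$-gonal locus, which has codimension $g-2m+2\geq2$.

\smallskip
\underline{Step 2}: $\mathcal D_m\subset\cP$. We bound the dimension of the pairs $(C',M')$ with $\deg M'=k$ and $h^0(M')=3$, where $C'$ has no automorphisms. The curve $C$ above satisfies this open condition. Suppose that $|M'|$ maps $C'$ with degree $\mu$ onto a plane curve of degree $e\geq2$ and geometric genus $\gamma$. Then $\mu\neq2$. Such plane curves depend on $3e+\gamma-1$ parameters \cite{AC81}. If $\mu=1$, the pairs depend on at most $3e+g-9+(k-e)\leq5k-11$ parameters. If $\mu\geq3$, counting branch points and base points gives at most
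$$(3e+\gamma-9)+\big(2g-2-\mu(2\gamma-2)\big)+(k-\mu e)=5k-9-(\mu-3)(e-2)-(2\mu-1)\gamma\leq5k-9 .$$
So near a general point of $\mathcal D_m$, the incomplete series form a locus of dimension at most $(5k-9)+(k-1)=3g-4$. Every component of $\G^r_d$ has dimension at least $3g-3$. A component containing $\mathcal D_m$ therefore contains complete series, and equals $\cP$. Thus each $\mathcal D_m$ gives a contracted divisor of $\cH_{d,g,r}$, and these divisors are distinct.

\smallskip
\underline{Step 3}: independence. A series that is not very ample yields a $g^{r-1}_{d-2}$, whose Brill--Noether number is $2-r\leq-2$. By \cite{EH89}, curves with such a series have codimension at least two in $\mg$. Let $\phi$ be a rational function on $\cH_{d,g,r}$ whose divisor is a combination of contracted divisors. There is a big open subset $U'$ over which $\phi$ is a unit and every $g^r_d$ is very ample. Units on $\mathrm{PGL}_{r+1}$ are constant, so $\phi$ descends to the normalization of $\cP_{U'}$. This is irreducible and proper over $U'$. Hence $\phi$ is integral over $\OO(U')=\CC$, and so it is constant.
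\end{proof}

\end{document}
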